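\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Sg}{\mathbf{S}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ctimes}{\widehat{\otimes}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Grk}{\operatorname{Grk}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
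\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\title{Goldie ranks of Iwasawa algebras and induction from finite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a compact $p$-adic analytic group, possibly with torsion, and let $k$ be a
sufficiently large finite field of characteristic $p$. We prove the analog of Moody's
induction theorem for $k[[G]]$: its Grothendieck group is generated by modules induced
from finite subgroups. For pro-$p$ groups we also find the relations. It follows that
the Goldie rank of a prime Iwasawa algebra, in characteristic $p$ or $0$, is the least
common multiple of the orders of the finite subgroups of $G$, and that $G$ satisfies
the strong Atiyah conjecture.
\end{abstract}
\maketitle
\markright{GOLDIE RANKS OF IWASAWA ALGEBRAS}

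\section{Introduction}
This paper solves the Goldie rank problem for Iwasawa algebras.

Fix a prime $p$. By an \emph{analytic group} we mean a compact $p$-adic analytic group.
Let $G$ be such a group, let $k$ be a finite field of characteristic $p$, and let $\Oo$
be the ring of integers in a finite extension of $\Q_p$. For $R=k$ or $R=\Oo$, the
Iwasawa algebra $R[[G]]$ is the inverse limit of the group algebras of the finite
continuous quotients of $G$. It is Noetherian. When it is prime, its fraction ring is
$\operatorname{Mat}_r(D)$ for a skew-field $D$, and $r$ is its \emph{Goldie rank},
denoted by $\Grk(R[[G]])$.

There is a version of this invariant that does not require primeness. Choose an open
normal uniform pro-$p$ subgroup $U\subset G$. Then $R[[U]]$ is a domain, and the
\emph{rank} of a finitely generated $R[[G]]$-module $M$ is
$$\rk M:=\frac{\dim_{\Frac R[[U]]}\bigl(\Frac R[[U]]\otimes_{R[[U]]}M\bigr)}{[G:U]}.$$
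It does not depend on $U$. The problem is to find the denominators of these numbers.
For a finite subgroup $F\subset G$, the module $R[[G/F]]$ has rank $1/|F|$. So the best
possible common denominator is $\lcm(G)$, the least common multiple of the orders of
the finite subgroups of $G$.

\subsection{Known results}
For group algebras of polycyclic-by-finite groups, the corresponding statement was known
as the Goldie rank conjecture. Moody \cite{Moody} proved it by showing that the
Grothendieck group of finitely generated modules is generated by modules induced from
finite subgroups. His theorem does not pass to completions in any evident way, because
an Iwasawa algebra has many modules that do not come from a discrete subgroup.

For Iwasawa algebras the answer is known when $G$ has no elements of order $p$. In that
case $R[[G]]$ has finite global dimension, and everything reduces to projective modules.
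This is how one shows that $R[[G]]$ is a domain for torsion-free $G$, see
\cite{Neumann,AB,FL}. The Grothendieck group of $k[[G]]$ is studied in \cite{AW} under the
same assumption. For a general $G$, the ranks appear in \cite{BLLS} as growth rates of
Betti numbers in towers of covers. The available common denominator is then the index of
an open subgroup without $p$-torsion times the denominator for that subgroup. As far as
we know, both the Goldie rank and the analog of Moody's theorem have remained open in
the presence of $p$-torsion.

The problem is related to the strong Atiyah conjecture. For a group $\Gamma$ with
$\lcm(\Gamma)<\infty$, it predicts that the von Neumann rank of every matrix over
$\C[\Gamma]$ lies in $\frac{1}{\lcm(\Gamma)}\Z$. For torsion-free analytic groups this
goes back to Farkas and Linnell \cite{FL}. For linear groups in characteristic $0$ it is
listed as open in \cite{JKS}.

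\subsection{Main result}
We write $\Lambda_G:=k[[G]]$. Let $G_0(\Lambda_G)$ be the Grothendieck group of all
finitely generated $\Lambda_G$-modules, and let $K_i(\Lambda_G)$ be the usual K-groups.

\begin{defi}
The field $k$ is \emph{large for $G$} if it contains a primitive $m$th root of unity
whenever $m$ is prime to $p$ and $G$ has an element of order $m$.
\end{defi}

Every $k$ is large for a pro-$p$ group. In general, $k$ has a finite extension that is
large for $G$.

\begin{Thm}\label{Thm:main}
Let $G$ be an analytic group.
\begin{enumerate}
\item We have $K_i(\Lambda_G)=0$ for all $i<0$.
\item If $k$ is large for $G$, then $G_0(\Lambda_G)$ is generated by the modules
$\Lambda_G\otimes_{k[F]}V$, where $F\subset G$ is a finite subgroup and $V$ is a finite
dimensional representation of $F$.
\item If $G$ is a pro-$p$ group, then $G_0(\Lambda_G)$ has a presentation with generators
$[F]:=[k[[G/F]]]$, for the finite subgroups $F\subset G$, and relations
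$$[gFg^{-1}]=[F]\quad (g\in G),\qquad [F']=[F:F']\cdot[F]\quad (F'\subset F).$$
\end{enumerate}
\end{Thm}

The assumption on $k$ in (2) cannot be dropped, see Example \ref{Ex:small}. It is not
needed for ranks.

\begin{Thm}\label{Thm:Goldie}
Let $R=k$ or $R=\Oo$. The ranks of the finitely generated $R[[G]]$-modules generate the
group $\frac{1}{\lcm(G)}\Z$. If $R[[G]]$ is prime, then
$$\Grk(R[[G]])=\lcm(G).$$
\end{Thm}

By \cite[Theorem A]{AB}, the algebra $k[[G]]$ is prime exactly when $G$ has no nontrivial
finite normal subgroups. In that case $\Oo[[G]]$ is prime too, since its reduction
modulo a uniformizer is.

\begin{Cor}\label{Cor:Atiyah}
Let $\Gamma$ be any subgroup of an analytic group $G$. The von Neumann rank of every
matrix over $\C[\Gamma]$ lies in $\frac{1}{\lcm(G)}\Z$. In particular, the strong Atiyah
conjecture holds for $G$, and for every $\Gamma\subset G$ with $\lcm(\Gamma)=\lcm(G)$.
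\end{Cor}

Two questions are left open. We prove the induction theorem itself only in characteristic
$p$. Also, Corollary \ref{Cor:Atiyah} does not cover all linear groups, because a
$p$-adic closure can have larger finite subgroups than the original group.

\subsection{Ideas of proof and structure of the paper}
The strategy has a parallel in the paper of Losev and Panin \cite{LP}. They compute the index of
an equivariant Azumaya algebra by following a Grothendieck group to the generic point and
proving that this group is covered by the Grothendieck group of a category of
representations. The index is then a GCD of dimensions. Theorem \ref{Thm:main}(2) is the
surjectivity statement in our setting, and it expresses $[G:U]/\Grk$ as the GCD of the
dimensions of the representations of $G/U$ induced from finite subgroups of $G$.
In \cite{LP} surjectivity is deduced from a theorem of Merkurjev. That theorem is not
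available here, and our proof has three steps.

The first step, in Section \ref{S_gen}, shows that the modules $k[[G/F]]$ generate the
bounded derived category as a thick subcategory. For finite groups compare
\cite{Carlson}. We use Serre's tensor induction of resolutions \cite{Serre_disc}, see
also \cite{Symonds} for the profinite case. The terms of the resulting resolution are not
finitely generated. We overcome this by a finiteness theorem for invariants, proved by a
retraction from a wreath product.

Thick generation alone says nothing about $G_0$, because it allows passing to direct
summands. The obstruction lies in negative K-theory. The second step, in Section
\ref{S_sing}, expresses the nonconnective K-theory of the singularity category of
$\Lambda_G$ through the normalizers of chains of finite $p$-subgroups. This is modeled on
the formulas of Brown \cite{Brown} and Webb \cite{Webb} for Tate--Farrell cohomology,
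extended to profinite groups in \cite{Scheiderer}.

In the third step we use that each of these normalizers has a nontrivial finite normal
$p$-subgroup. Factoring it out changes neither $G_0$ nor the negative K-groups, so we can
prove all parts of Theorem \ref{Thm:main} by induction. This is done in Section
\ref{S_rank}, where we also deduce Theorem \ref{Thm:Goldie} and Corollary
\ref{Cor:Atiyah}. Section \ref{S_example} contains examples.

\section{Generators of the derived category}\label{S_gen}

\subsection{Main result on generators}
We use the following facts, see \cite[Chapters 4, 7, 8, 9]{DDMS}. Closed subgroups of
analytic groups are analytic, and so are quotients by closed normal subgroups. An
analytic group has finitely many conjugacy classes of finite $p$-subgroups. A uniform
group $U$ is torsion-free, and $R[[U]]$ is a local Noetherian domain of finite global
dimension. So finitely generated $R[[U]]$-modules have finite resolutions by finitely
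generated free modules. If $u_1,\ldots,u_d$ is a minimal generating set of $U$, then the
monomials
$$b^\alpha=(u_1-1)^{\alpha_1}\cdots(u_d-1)^{\alpha_d}$$
form a topological basis of $\Lambda_U$. The filtration by powers of the augmentation
ideal is the filtration by degree in this basis, and $\gr\Lambda_U$ is a polynomial
algebra in $d$ variables.

For a closed subgroup $H\subset G$, the right $\Lambda_H$-module $\Lambda_G$ is a product
of copies of $\Lambda_H$, and so is flat. We write $\Ind_H^G$ for the exact functor
$\Lambda_G\ctimes_{\Lambda_H}\bullet$ on profinite modules. On finitely generated modules
it is the ordinary tensor product.

Let $\D(G)$ be the bounded derived category of finitely generated $\Lambda_G$-modules.

\begin{Thm}\label{Thm:gen}
The modules $k[[G/F]]$, where $F$ runs over the finite $p$-subgroups of $G$, generate
$\D(G)$ as a thick subcategory.
\end{Thm}

The proof takes the rest of the section.

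\subsection{Slices}
\begin{Lem}\label{Lem:slice}
Let $G$ be a closed subgroup of an analytic group $\widehat G$. Let $F'\subset\widehat G$
be a finite subgroup, and set $S:=\widehat G/F'$.
\begin{enumerate}
\item Let $s\in S$ have stabilizer $F$ in $G$. There is a compact $F$-stable subset
$B\subset S$ containing $s$ such that $G\times^F B\rightarrow S$ is a homeomorphism onto
an open subset.
\item As a $\Lambda_G$-module, $k[[S]]$ is a finite direct sum of modules
$\Ind_F^G V$, with $F$ finite and $V$ a profinite $k[F]$-module.
\end{enumerate}
\end{Lem}
\begin{proof}
Conjugating $F'$, we may assume that $s$ is the base point, so $F=G\cap F'$. Choose an
$F$-stable complement to $\Lie G$ in the $\Q_p$-vector space $\Lie\widehat G$, and an
$F$-stable lattice $\mathfrak m$ in this complement. For large $n$, set
$B_n:=\exp(p^n\mathfrak m)s$. This set is compact and $F$-stable.

By the inverse function theorem, there is an open normal subgroup $U\subset G$ such that
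$U\times B_n\rightarrow S$ is an open embedding for all large $n$. The compact sets
$\{g\in G\mid gB_n\cap B_n\neq\varnothing\}$ decrease and have intersection $F$. So they
lie in $UF$ for large $n$. Fix such an $n$. If $gb=b'$ with $b,b'\in B_n$, write $g=uf$
with $u\in U,f\in F$. Then $u(fb)=b'$, which forces $u=1$. Hence
$G\times^FB_n\rightarrow S$ is injective. Its source is compact and its image is open.
This proves (1).

To prove (2), cover $S$ by finitely many sets $GB$ as in (1). They are open and closed.
A $G$-stable open and closed subset of $G\times^FB$ has the form $G\times^FB'$, so we can
make the cover disjoint. It remains to note that $k[[G\times^FB']]=\Ind_F^Gk[[B']]$.
\end{proof}

\subsection{Invariants of finite groups}
\begin{Prop}\label{Prop:endo}
For a finite subgroup $F\subset G$, the module $k[[G/F]]$ is Noetherian as a module over
its endomorphism ring $\End_{\Lambda_G}(k[[G/F]])$.
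\end{Prop}
\begin{proof}
Let $U\subset G$ be an open normal uniform subgroup, and set $A:=\Lambda_U$. The group
$F$ acts on $A$ by conjugation. The ring of invariants $A^F$ acts on $k[[G/F]]$ by right
multiplication, and these operators are $\Lambda_G$-linear. As a right $A^F$-module,
$k[[G/F]]$ is a direct sum of $[G:UF]$ copies of $A$. So it is enough to show that $A$ is
a Noetherian right $A^F$-module.

{\it Step 1}. Let $\widehat U$ be the group of all maps $F\rightarrow U$, with $F$ acting
by right translations, and set $\widehat A:=k[[\widehat U]]$. The tensor products
$\bigotimes_{f\in F}b^{\alpha(f)}$ form a topological basis of $\widehat A$, and $F$
permutes them. Filter $\widehat A$ by the total degree. Taking sums over orbits, we see
that $\gr(\widehat A^F)=(\gr\widehat A)^F$. Now $\gr\widehat A$ is a commutative
polynomial algebra. By Noether's theorem, $(\gr\widehat A)^F$ is Noetherian and
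$\gr\widehat A$ is finitely generated over it. The filtrations are complete, so
$\widehat A$ is a Noetherian right $\widehat A^F$-module.

{\it Step 2}. Embed $U$ into $\widehat U$ by sending $u$ to the map $f\mapsto fuf^{-1}$.
This embedding is $F$-equivariant. Apply Lemma \ref{Lem:slice}(1) to the groups
$U\rtimes F\subset\widehat U\rtimes F$ and the base point of
$(\widehat U\rtimes F)/F=\widehat U$. We get a compact $F$-stable subset
$B\subset\widehat U$ containing $1$ such that $U\times B\rightarrow\widehat U$ is an open
embedding. Define a continuous linear map $r:\widehat A\rightarrow A$ by $r(ub)=u$ for
$u\in U,b\in B$, and by $r(x)=0$ for $x\in\widehat U\setminus UB$. It is left $A$-linear,
it is $F$-equivariant, and it is the identity on $A$.

In particular, $r(\widehat A^F)=A^F$. Hence $r(J\widehat A^F)=J$ for every right
$A^F$-submodule $J\subset A$. So a strictly increasing chain of submodules $J$ gives a
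strictly increasing chain of submodules $J\widehat A^F$. By Step 1 such a chain is finite.
\end{proof}

\subsection{Completion of the proof}
Let $\T\subset\D(G)$ be the thick subcategory from Theorem \ref{Thm:gen}. We view $\D(G)$
as a full subcategory of the bounded derived category of all abstract
$\Lambda_G$-modules. An object $Y$ of the larger category will be called \emph{good} if
every morphism $M\rightarrow Y$ with $M\in\D(G)$ factors through an object of $\T$. The
first part of the next lemma is a standard argument on compact objects, compare
\cite{Neeman}.

\begin{Lem}\label{Lem:good}
Good objects are closed under shifts and extensions. If $F$ is a finite $p$-subgroup and
$V$ is a profinite $k[F]$-module, then $\Ind_F^GV$ is good.
\end{Lem}
\begin{proof}
Shifts are clear. Let $Y'\rightarrow Y\rightarrow Y''$ be an exact triangle with $Y',Y''$
good, and let $\varphi:M\rightarrow Y$ be a morphism with $M\in\D(G)$. The composition
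$M\rightarrow Y''$ factors through some $Z''\in\T$. Let $M'\in\D(G)$ be the fiber of
$M\rightarrow Z''$. The composition $M'\rightarrow M\rightarrow Y$ lifts to $Y'$, and the
lift factors through some $Z'\in\T$. Then $\varphi$ factors through the homotopy pushout
of $M\leftarrow M'\rightarrow Z'$. This pushout is an extension of $Z''$ by $Z'$, and so
lies in $\T$.

The augmentation ideal of $k[F]$ is nilpotent. So $V$ has a finite filtration by closed
submodules whose quotients are products $k^I$ of trivial modules. Set $X:=k[[G/F]]$.
Since $\Ind_F^G(k^I)=X^I$, it remains to check that $X^I$ is good.

Let $M\in\D(G)$. Resolving $M$ by finitely generated free modules, we see that the
$\End(X)$-module $\Hom(M,X)$ is a subquotient of a finite direct sum of copies of $X$.
By Proposition \ref{Prop:endo}, it has finitely many generators
$\varphi_1,\ldots,\varphi_n$. Then every element of $\Hom(M,X^I)=\Hom(M,X)^I$ factors
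through $(\varphi_1,\ldots,\varphi_n):M\rightarrow X^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:gen}]
Let $M$ be a finitely generated module. We need to show that $M\in\T$. A Sylow pro-$p$
subgroup of $G$ is open of index prime to $p$, so $M$ is a direct summand of a module
induced from it. Hence we may assume that $G$ is pro-$p$.

Let $U\subset G$ be an open normal uniform subgroup, and set $Q:=G/U$. The
Kaloujnine--Krasner embedding realizes $G$ as a closed subgroup of the wreath product
$\widehat G:=U\wr Q$. Let $L_\bullet$ be a finite resolution of the trivial module $k$ by
finitely generated free $\Lambda_U$-modules, and fix bases of its terms. The completed
tensor product $C_\bullet$ of $|Q|$ copies of $L_\bullet$ is a finite resolution of $k$ by
$k[[\widehat G]]$-modules, where $Q$ permutes the factors according to the sign rule.

Each term of $C_\bullet$ is a finite direct sum indexed by $Q$-orbits of tuples of basis
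elements. The summand of a tuple is induced from a sign character of its stabilizer
$F'\subset Q$. A $p$-group has no nontrivial characters over $k$, so this summand is
$k[[\widehat G/F']]$. By Lemma \ref{Lem:slice}(2), each term of $C_\bullet$ restricts to
$G$ as a finite direct sum of modules $\Ind_F^GV$ with $F$ finite.

Now $C_\bullet\ctimes_kM$, with the diagonal action of $G$, is a finite resolution of $M$.
We have $(\Ind_F^GV)\ctimes_kM\cong\Ind_F^G(V\ctimes_kM)$. So the terms of this
resolution are good by Lemma \ref{Lem:good}, and therefore $M$ is good. The identity of
$M$ then factors through an object of $\T$, which means that $M\in\T$.
\end{proof}

\section{K-theory of the singularity category}\label{S_sing}

\subsection{Main result on singularity categories}
We regard derived categories as small stable $\infty$-categories, and write $K$ for the
nonconnective K-theory spectrum, see \cite{Schlichting} and \cite[Section 9]{BGT}. We need
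the following properties.
\begin{itemize}
\item[(K1)] A Verdier quotient gives a cofiber sequence
$K(\mathcal A)\rightarrow K(\mathcal B)\rightarrow K(\mathcal B/\mathcal A)$. A fully
faithful exact functor whose image generates the target as a thick subcategory induces an
equivalence on $K$.
\item[(K2)] For the perfect complexes over a ring $\Lambda$, the homotopy groups of $K$
are the groups $K_i(\Lambda)$. For $i\leqslant0$ they do not change when we factor out a
nilpotent ideal.
\item[(K3)] For the bounded derived category of a Noetherian abelian category, $\pi_0K$ is
the Grothendieck group and $\pi_iK=0$ for $i<0$, \cite[Theorem 7]{Schlichting}.
\end{itemize}

In this section a \emph{$G$-set} is a set, without topology, on which $G$ acts with
finitely many orbits and closed stabilizers. For points $x,y$ of a $G$-set $X$, put
$T(x,y):=\{g\in G\mid gx=y\}$. Consider the $k$-linear category with objects $x\in X$ and
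morphism spaces $k[[T(x,y)]]$. Let $\D(X)$ be the bounded derived category of its finitely
generated modules. We write $M_x$ for the value of $M\in\D(X)$ at $x$. Thus $\D(X)$ is the
direct sum of the categories $\D(G_x)$ over representatives $x$ of the orbits.

An equivariant map $f:X\rightarrow Y$ gives a functor between these linear categories.
Extension of scalars along it is given on each orbit by $\Ind_{G_x}^{G_{f(x)}}$, and so is
exact. This makes $X\mapsto\D(X)$ a functor to stable $\infty$-categories.

For a finite $p$-subgroup $F$ and a fixed point $x\in X^F$, let $P(F,x)\in\D(X)$ be the
module with
$$P(F,x)_y=k[[T(x,y)/F]].$$
It corresponds to $k[[G_x/F]]\in\D(G_x)$. The map $f$ sends $P(F,x)$ to $P(F,f(x))$.

Let $F_0=\{1\},F_1,\ldots,F_m$ represent the conjugacy classes of finite $p$-subgroups of
$G$, listed so that their orders do not decrease. Let $\D_j(X)\subset\D(X)$ be the thick
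subcategory generated by the objects $P(F_i,x)$ with $i\leqslant j$. These subcategories
are functorial in $X$. The category $\D_0(X)$ consists of the perfect complexes, and
$\D_m(X)=\D(X)$ by Theorem \ref{Thm:gen}. Set
$$\KK(X):=K(\D_0(X)),\quad \GG(X):=K(\D(X)),\quad \Sg(X):=K(\D(X)/\D_0(X)).$$

Let $\Delta_\bullet$ be the nerve of the poset of nontrivial finite $p$-subgroups of $G$.
So $\Delta_n$ consists of the chains $P_0\subseteq\ldots\subseteq P_n$, and it is a $G$-set
under conjugation. We write $|\cdot|$ for the realization of a simplicial spectrum, and
$\pt$ for the one-point $G$-set.

\begin{Thm}\label{Thm:sing}
The natural map $|\Sg(\Delta_\bullet)|\rightarrow\Sg(\pt)$ is an equivalence.
\end{Thm}

We prove this one layer of the filtration at a time. Until the end of Section
\ref{SS_normalizer}, fix $j\geqslant1$ and set $F:=F_j$ and $N:=N_G(F)$.

\subsection{Localization in cohomology}
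A maximal subgroup $F'\subset F$ is normal of index $p$. Choose a generator $t$ of $F/F'$.
The exact sequence
$$0\rightarrow k\rightarrow k[F/F']\xrightarrow{t-1}k[F/F']\rightarrow k\rightarrow0$$
defines a class in $H^2(F,k)$ that restricts to zero on $F'$. Let $a\in H^d(F,k)$ be the
product of these classes over all maximal subgroups. Then $a$ restricts to zero on every
proper subgroup of $F$. Also, the cone of $a:k\rightarrow k[d]$ lies in the thick
subcategory generated by the modules $k[F/F']$.

The next lemma is the usual localization theorem of Smith theory, for profinite sets.

\begin{Lem}\label{Lem:Smith}
For a profinite set $S$ with a continuous action of $F$, the map
$$H^*(F,k[[S^F]])[a^{-1}]\rightarrow H^*(F,k[[S]])[a^{-1}]$$
is an isomorphism.
\end{Lem}
\begin{proof}
Write $S=\varprojlim S_i$ for finite $F$-sets $S_i$. Then $S^F=\varprojlim S_i^F$, and so
$$k[[S]]/k[[S^F]]=\varprojlim k[S_i]/k[S_i^F].$$
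Each $k[S_i]/k[S_i^F]$ is a direct sum of modules induced from proper subgroups. So $a$
annihilates its cohomology, by Shapiro's lemma. The cohomology of $F$ commutes with inverse
limits of finite modules. Hence $a$ annihilates $H^*(F,k[[S]]/k[[S^F]])$, and the claim
follows from the long exact sequence.
\end{proof}

\begin{Lem}\label{Lem:Hom}
For a $G$-set $X$, a point $x\in X^F$ and $M\in\D(X)$, we have
$$\Hom^*_{\D(X)/\D_{j-1}(X)}(P(F,x),M)=H^*(F,M_x)[a^{-1}].$$
\end{Lem}
\begin{proof}
Set $P:=P(F,x)$. By adjunction, $\Hom^*_{\D(X)}(P,M)=H^*(F,M_x)$. The class $a$ acts
through the induced morphism $P\rightarrow P[d]$. The cone of this morphism lies in
$\D_{j-1}(X)$, since every proper subgroup of $F$ is conjugate to some $F_i$ with $i<j$.
So $a$ becomes invertible in the quotient, and we get a map from the right hand side to
the left hand side.

Denote the right hand side by $\Phi(M)$. It is a cohomological functor of $M$, and we
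claim that it vanishes on $\D_{j-1}(X)$. Indeed, for $i<j$ we have $P(F_i,x')_x=k[[S]]$,
where $S=T(x',x)/F_i$. No conjugate of $F$ lies in $F_i$, so $S^F=\varnothing$, and Lemma
\ref{Lem:Smith} applies.

A morphism in the quotient is represented by a diagram $P\rightarrow M'\leftarrow M$, where
the cone of $M\rightarrow M'$ lies in $\D_{j-1}(X)$. Then $\Phi(M)\cong\Phi(M')$, which
proves surjectivity. A morphism $P\rightarrow M$ that vanishes in the quotient factors
through an object of $\D_{j-1}(X)$, and so is annihilated by a power of $a$. This proves
injectivity.
\end{proof}

\subsection{Comparison with the normalizer}\label{SS_normalizer}
For a $G$-set $X$, put $\EE_j(X):=K(\D_j(X)/\D_{j-1}(X))$.

Now let $Y$ be an $N$-set on which $F$ acts trivially. We view $Y$ as a subset of the
$G$-set $G\times^NY$. Let $\D'(Y)\subset\D(G\times^NY)$ be the thick subcategory generated
by $\D_{j-1}(G\times^NY)$ and the objects $P(F,y)$ with $y\in Y$. Put
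$$\EE'(Y):=K\bigl(\D'(Y)/\D_{j-1}(G\times^NY)\bigr).$$
This is a functor of $Y$.

We can take $Y=X^F$. It has finitely many $N$-orbits, because the stabilizers in $X$ have
finitely many conjugacy classes of finite $p$-subgroups. The action map
$G\times^NX^F\rightarrow X$ gives a map $\EE'(X^F)\rightarrow\EE_j(X)$, natural in $X$.

\begin{Prop}\label{Prop:compare}
The map $\EE'(X^F)\rightarrow\EE_j(X)$ is an equivalence.
\end{Prop}
\begin{proof}
Both quotient categories are generated by objects $P(F,x)$ with $x\in X^F$, and the
functor between them matches these generators. By (K1), it is enough to show that it is
bijective on graded morphisms from $P(F,x)$ to $P(F,x')$, for all $x,x'\in X^F$.

By Lemma \ref{Lem:Hom}, in the target these morphisms form the space
$H^*(F,k[[S]])[a^{-1}]$, where
$$S=\{g\in G\mid gx'=x\}/F.$$
Applying the same lemma to $G\times^NX^F$, we see that in the source they form the space
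$H^*(F,k[[S']])[a^{-1}]$, where
$$S'=\{g\in N\mid gx'=x\}/F.$$
The functor acts through the inclusion $S'\subset S$. A coset $gF$ is fixed by $F$ exactly
when $g\in N$. So $S'=S^F$, and we are done by Lemma \ref{Lem:Smith}.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{Thm:sing}]
By (K1), the functor $\Sg$ has a finite filtration with quotients $\EE_1,\ldots,\EE_m$.
Realization preserves cofiber sequences. So it is enough to show that
$|\EE_j(\Delta_\bullet)|\rightarrow\EE_j(\pt)$ is an equivalence for each $j\geqslant1$.
By Proposition \ref{Prop:compare}, this map is identified with
$$|\EE'(\Delta_\bullet^F)|\rightarrow\EE'(\pt).$$

The simplicial set $\Delta_\bullet^F$ is the nerve of the poset of nontrivial finite
$p$-subgroups $P$ normalized by $F$. We use the contraction of Brown and Quillen
\cite{Brown,Quillen}. For $P$ in this poset, $PF$ is also in the poset, and
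$$P\subseteq PF\supseteq F.$$
These inclusions give $N$-equivariant simplicial homotopies that connect the identity of
$\Delta_\bullet^F$ with the constant map to the $N$-fixed vertex $F$. The functor $\EE'$
preserves simplicial homotopies. So the displayed map is an equivalence.
\end{proof}

\section{Induction and Goldie ranks}\label{S_rank}

\subsection{Projective modules}
\begin{Lem}\label{Lem:proj}
If $k$ is large for $G$, then $K_0(\Lambda_G)$ is generated by modules induced from finite
subgroups of order prime to $p$.
\end{Lem}
\begin{proof}
Let $U\subset G$ be an open normal pro-$p$ subgroup, and set $Q:=G/U$. The kernel of
$\Lambda_G\rightarrow k[Q]$ is topologically nilpotent, so
$K_0(\Lambda_G)\cong K_0(k[Q])$. By the Schur--Zassenhaus theorem, every subgroup of $Q$
of order prime to $p$ lifts to a finite subgroup of $G$. In particular, $k$ is large for
$Q$, and it is enough to prove the lemma for $Q$.

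By Brauer's theorem, \cite[Section 17.2]{Serre_rep}, the group $K_0(k[Q])$ is generated by
modules induced from projective modules over elementary subgroups. An elementary subgroup
is a product $E'\times E_p$, where $E_p$ is a $p$-group and $|E'|$ is prime to $p$. Every
projective module over such a product is induced from $E'$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
For a pro-$p$ analytic group $H$, let $A(H)$ be the abelian group with the generators and
relations listed in (3). The relations hold in $G_0(\Lambda_H)$, because the composition
factors of $k[F/F']$ are trivial. So we have a map $\alpha:A(H)\rightarrow G_0(\Lambda_H)$
that commutes with induction and conjugation. Part (3) says that $\alpha$ is bijective.

\begin{proof}
We use induction on the largest order of a finite $p$-subgroup of $G$. When this order is
$1$, the simplicial set $\Delta_\bullet$ is empty and the argument below applies with
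Step 1 omitted.

{\it Step 1}. We claim that the theorem holds for the stabilizer $H$ of any chain
$P_0\subseteq\ldots\subseteq P_n$ in $\Delta_n$. The subgroup $P:=P_0$ is nontrivial and
normal in $H$. The finite $p$-subgroups of $H/P$ are the groups $F/P$, where $F\supset P$
is a finite $p$-subgroup of $H$. So the inductive hypothesis applies to $H/P$. If $k$ is
large for $G$, then it is large for $H/P$.

The kernel of $\Lambda_H\rightarrow\Lambda_{H/P}$ is nilpotent. So (1) for $H$ follows from
(K2). For the same reason, inflation is an isomorphism
$G_0(\Lambda_{H/P})\xrightarrow{\sim}G_0(\Lambda_H)$. It sends modules induced from $F/P$
to modules induced from $F$, which gives (2) for $H$. When $G$ is pro-$p$, the map
$A(H/P)\rightarrow A(H)$ given by $[F/P]\mapsto[F]$ is an isomorphism, with inverse
$[F]\mapsto[FP:F]\cdot[FP/P]$. This gives (3) for $H$.

{\it Step 2}. Let $H$ be any closed subgroup of $G$. Consider the cofiber sequence
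$\KK(G/H)\rightarrow\GG(G/H)\rightarrow\Sg(G/H)$. By (K3), it gives isomorphisms
$\pi_i\Sg(G/H)\cong K_{i-1}(\Lambda_H)$ for $i<0$, and an exact sequence
\begin{equation}\label{eq:exact}
K_0(\Lambda_H)\rightarrow G_0(\Lambda_H)\rightarrow\pi_0\Sg(G/H)\rightarrow
K_{-1}(\Lambda_H)\rightarrow0.
\end{equation}
So (1) holds for $H$ if and only if $\Sg(G/H)$ is connective and
$G_0(\Lambda_H)\rightarrow\pi_0\Sg(G/H)$ is surjective.

By Step 1, all spectra $\Sg(\Delta_n)$ are connective. Hence their realization is
connective, and its $\pi_0$ is a quotient of $\pi_0\Sg(\Delta_0)$. By Theorem
\ref{Thm:sing}, the spectrum $\Sg(\pt)$ is connective and the composition
\begin{equation}\label{eq:onto}
\bigoplus_{j=1}^mG_0(\Lambda_{N_G(F_j)})\xrightarrow{\Ind}G_0(\Lambda_G)\rightarrow
\pi_0\Sg(\pt)
\end{equation}
is surjective. This proves (1) for $G$.

{\it Step 3}. By (\ref{eq:exact}) and (\ref{eq:onto}), the group $G_0(\Lambda_G)$ is
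generated by projective modules and by modules induced from the groups $N_G(F_j)$ with
$j\geqslant1$. So (2) follows from Lemma \ref{Lem:proj} and Step 1.

{\it Step 4}. Let $G$ be pro-$p$. By Theorem \ref{Thm:sing}, the square
$$\begin{array}{ccc}
|\KK(\Delta_\bullet)|&\longrightarrow&|\GG(\Delta_\bullet)|\\
\downarrow&&\downarrow\\
\KK(\pt)&\longrightarrow&\GG(\pt)
\end{array}$$
is a homotopy pushout. Its terms are connective by (1) and (K3). So it gives a pushout of
abelian groups on $\pi_0$. We use this pushout to define
$\gamma:G_0(\Lambda_G)\rightarrow A(G)$.

For the stabilizer $H$ of a chain, Step 1 gives a map
$G_0(\Lambda_H)\cong A(H)\rightarrow A(G)$. These maps commute with induction and
conjugation, so they define a map on $\pi_0|\GG(\Delta_\bullet)|$. On
$K_0(\Lambda_G)=\Z\cdot[\Lambda_G]$, send $[\Lambda_G]$ to the generator of the trivial
subgroup. The two maps agree on $\pi_0|\KK(\Delta_\bullet)|$, because this group is
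generated by the classes of the free modules $\Lambda_H$. This defines $\gamma$.

By construction, $\alpha\circ\gamma$ is the identity. The image of $\gamma$ contains the
generator of the trivial subgroup. For $F\neq\{1\}$, it contains $[F]$, which comes from
$A(N_G(F))$. So $\gamma$ is surjective, and $\alpha$ is bijective.
\end{proof}

\subsection{Goldie ranks}
\begin{proof}[Proof of Theorem \ref{Thm:Goldie}]
The rank is additive, and can be computed from a finite free resolution over $R[[U]]$.
In particular, it does not change under a finite extension of $k$. So for $R=k$ we may
assume that $k$ is large for $G$. For a finite subgroup $F$, the module $\Ind_F^GV$ is
free over $\Lambda_U$ of rank $[G:UF]\dim V$. Hence
$$\rk\Ind_F^GV=\dim V/|F|.$$
By Theorem \ref{Thm:main}(2), all ranks lie in $\frac{1}{\lcm(G)}\Z$.

Let $R=\Oo$, with uniformizer $\varpi$. Factoring out the $\varpi$-torsion submodule does
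not change the rank, so let $M$ have no $\varpi$-torsion. A finite free resolution of $M$
over $\Oo[[U]]$ remains exact modulo $\varpi$. So $\rk M=\rk(M/\varpi M)$, and this number
lies in $\frac{1}{\lcm(G)}\Z$ by the previous case. In both cases the ranks $1/|F|$ of the
modules $R[[G/F]]$ generate $\frac{1}{\lcm(G)}\Z$.

Finally, the localization of $R[[G]]$ at the nonzero elements of $R[[U]]$ is a crossed
product of $\Frac R[[U]]$ with $G/U$. It is Artinian, and so is the fraction ring of
$R[[G]]$. Suppose that it is $\operatorname{Mat}_r(D)$. The free module has rank $1$, so
the simple module has rank $1/r$. The simple module is a localization of a finitely
generated $R[[G]]$-module. Hence the ranks generate $\frac1r\Z$, and $r=\lcm(G)$.
\end{proof}

\subsection{Von Neumann ranks}
\begin{proof}[Proof of Corollary \ref{Cor:Atiyah}]
Let $B$ be an $m\times n$ matrix over $\C[\Gamma]$. Its von Neumann rank does not change
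if we replace $\Gamma$ by the finitely generated subgroup on which $B$ is supported. Embed
$G$ into a general linear group over $\Z_p$, and let $G_i\subset G$ be the congruence
subgroup of level $p^i$. Let $r_i$ be the rank of the linear map
$\C[G/G_i]^m\rightarrow\C[G/G_i]^n$ given by $B$.

The L\"uck approximation theorem with complex coefficients \cite{Jaikin} says that the von
Neumann rank of $B$ is the limit of its normalized ranks over the finite groups
$\Gamma/(\Gamma\cap G_i)$. These normalized ranks are equal to $r_i/[G:G_i]$.

The coefficients of $B$ generate a finitely generated field, which embeds into a finite
extension of $\Q_p$. Neither this embedding nor rescaling $B$ changes the numbers $r_i$.
So we may assume that $B$ is a matrix over $\Oo[\Gamma]$. Let $M$ be the cokernel of
$B:\Oo[[G]]^m\rightarrow\Oo[[G]]^n$. The $\Oo$-rank of its module of $G_i$-coinvariants is
$n[G:G_i]-r_i$. By Harris's theorem, \cite[Theorem 2.1]{BLLS}, applied to $M$ as a
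$\Z_p[[G]]$-module, this number divided by $[G:G_i]$ tends to $\rk M$. So the von Neumann
rank of $B$ is $n-\rk M$, and Theorem \ref{Thm:Goldie} applies.
\end{proof}

\section{Examples of computation}\label{S_example}

\subsection{Special linear groups}
\begin{Prop}
Let $p$ be odd, and let $n>1$ be prime to $p-1$. Set $m:=\lfloor n/(p-1)\rfloor$. For
$R=k$ or $R=\Oo$, we have
$$\Grk\bigl(R[[\SL_n(\Z_p)]]\bigr)=p^{m+v_p(m!)}\prod_{i=2}^n(p^i-1).$$
\end{Prop}
\begin{proof}
Set $G:=\SL_n(\Z_p)$. A finite normal subgroup is centralized by an open subgroup, and so
consists of scalars. It is trivial by the assumption on $n$. So $R[[G]]$ is prime, and we
need to compute $\lcm(G)$. By the Schur--Zassenhaus theorem, its part prime to $p$ is that
of $|\SL_n(\F_p)|$, namely $\prod_{i=2}^n(p^i-1)$.

For the $p$-part we use Schur's argument, see \cite{Serre_bounds}. The cyclotomic
polynomials $\Phi_{p^s}$ are irreducible over $\Q_p$. So a nontrivial element of $p$-power
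order in $G$ has trace $n-pj$ with $1\leqslant j\leqslant m$. On a finite $p$-subgroup
$F$, the virtual character $\prod_{j=1}^m(\operatorname{tr}-n+pj)$ therefore vanishes away
from $1$. Hence $|F|$ divides its degree $p^mm!$. The bound is attained by a Sylow
$p$-subgroup of $(\Z/p)\wr S_m$ acting on $\Z[\zeta_p]^m\oplus\Z^{n-m(p-1)}$.
\end{proof}

For instance, $\F_3[[\SL_3(\Z_3)]]$ has Goldie rank $624$, while the first congruence
subgroup has index $5616$.

\subsection{Grothendieck groups}
\begin{Ex}
Let $p=2$ and $G=\Z_2\rtimes\{\pm1\}$. There are two conjugacy classes of nontrivial
finite subgroups, $F_1$ and $F_2$, both of order $2$. By Theorem \ref{Thm:main}(3), the
group $G_0(\Lambda_G)$ is generated by $[F_1],[F_2]$ with the relation $2[F_1]=2[F_2]$.
So it is $\Z\oplus\Z/2$, and the class of a module is not determined by its rank.
\end{Ex}

\begin{Ex}\label{Ex:small}
Let $k=\F_2$ and $G=(\Z/3)\rtimes\Z_2$, where a generator of $\Z_2$ acts by inversion. The
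field $k$ is not large for $G$. There is no $2$-torsion, so
$G_0(\Lambda_G)=K_0(\Lambda_G)=K_0(\F_2[S_3])$. This group is free on the projective cover
$P$ of the trivial module and the two-dimensional simple module $W$. The only nontrivial
finite subgroup of $G$ is $\Z/3$, and its two simple modules induce to $P$ and
$W\oplus W$. So induction from finite subgroups gives a subgroup of index $2$.
\end{Ex}

\end{document}
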